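\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\kr}{\mathscr H}
\newcommand{\krs}{\mathscr H_{(n)\mathrm{symp}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\core}{\mathfrak c}
\newcommand{\bk}{\mathbf k}
\newcommand{\ms}{\mathsf m}
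\newcommand{\J}{\mathsf J}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wri}{wr}

\begin{document}

\title[Symplectic $\mathfrak{sl}(n)$ homology]{Symplectic $\mathfrak{sl}(n)$ link homology is Khovanov--Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu defined a series of link invariants by Lagrangian Floer cohomology in nilpotent slices. He conjectured that, rationally, they are the $\mathfrak{sl}(n)$ homologies of Khovanov and Rozansky with the bigrading collapsed. We prove this for every $n\ge2$, and with integer coefficients. For $n=2$ this identifies the Seidel--Smith invariant with Khovanov homology over $\Z$, which Abouzaid and Smith had done in characteristic zero.
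\end{abstract}

\maketitle

\section{Introduction}

For each $n\geq 2$, the quantum $\mathfrak{sl}(n)$ polynomial of an oriented link $\kappa\subset S^3$ is the graded Euler characteristic of a bigraded theory $\kr^{i,j}_{(n)}(\kappa)$ due to Khovanov and Rozansky \cite{KR}. They worked over $\mathbb Q$. We use the integral version of Queffelec and Rose \cite{QR}, and write
\[
\kr^k_{(n)}(\kappa)=\bigoplus_{i+j=k}\kr^{i,j}_{(n)}(\kappa).
\]
In our conventions the differential raises $i$ by one, the variable $x$ in the homology $\Z[x]/x^n$ of the unknot raises $j$ by two, and the right-handed trefoil has homology in positive degrees $k$. If $\kappa^!$ denotes the mirror link, then $\kr^{i,j}_{(2)}(\kappa^!)$ is the Khovanov homology group $Kh^{i,-j}(\kappa)$; see \cite{LQR}.

Manolescu \cite{M} proposed a symplectic counterpart, extending the construction of Seidel and Smith \cite{SS} for $n=2$. Let $\kappa$ be the closure of a braid $\beta\in Br_m$ of writhe $\wri(\beta)$. In $\mathfrak{sl}(mn)$, intersect a nilpotent slice with a semisimple orbit that has $m$ simple (\emph{thin}) eigenvalues and $m$ (\emph{thick}) eigenvalues of multiplicity $n-1$. The resulting affine variety contains a Lagrangian $L_{\mathfrak m_0}\cong(\CP^{n-1})^m$, and braiding the thin eigenvalues produces a second Lagrangian $h_\beta L_{\mathfrak m_0}$. The main theorem of \cite{M} is that
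\[
\krs^*(\kappa)=HF^{*+(n-1)(m+\wri(\beta))}(L_{\mathfrak m_0},h_\beta L_{\mathfrak m_0})
\]
is a link invariant. Conjecture 1.1 of that paper predicts its rationalization. We determine the groups themselves.

\begin{theorem}\label{main}
For every $n\ge 2$, every oriented link $\kappa$ and every $k\in\Z$, there is an isomorphism of abelian groups
\[
\krs^k(\kappa)\cong\bigoplus_{i+j=k}\kr^{i,j}_{(n)}(\kappa^!).
\]
\end{theorem}

Both sides are computed by free complexes, so the statement holds with arbitrary coefficients. The case $n=2$ is the conjecture of Seidel and Smith.

\begin{corollary}
Over $\Z$, we have $Kh^k_{\mathrm{symp}}(\kappa)\cong\bigoplus_{i-j=k}Kh^{i,j}(\kappa)$.
\end{corollary}

The closest earlier result is that of Abouzaid and Smith \cite{AS1,AS2}, who proved the corollary over fields of characteristic zero. For $n>2$ the conjecture had remained open over every field; see the recent paper of Alishahi, Hendricks and Mak \cite{AHM}. Combining Theorem~\ref{main} with their spectral sequence, we find for instance that the $\mathfrak{sl}(n)$ homology over $\mathbb F_2$ of a two-periodic link has dimension at least that of its quotient. A different Floer theory, set in multiplicative Coulomb branches, has been related to combinatorial link homology in \cite{ADLSZ,LS}.

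The proof has three steps. First, a hyper-K\"ahler rotation turns Manolescu's variety into a resolved Slodowy slice, with the Lagrangian as a component of the core. A theorem of Ganatra, Pardon and Shende \cite{GPS3} then describes the Fukaya category by microlocal sheaves on a partial flag variety. Second, we compare the symplectic monodromy with the usual braid action on sheaves. We do not identify the functors. We show instead that the two functors attached to a generator have the same effect on microstalks, and that this forces their products to agree on the Lagrangian. Third, we compute the resulting groups using the integral formality theorem of Achar and Riche \cite{AR}.

Several ideas come from elsewhere. The second step is a form of the uniqueness of perverse equivalences, due to Chuang and Rouquier \cite{CR}. It is suggested by the perversity of wall-crossing functors \cite{Lo}, and it relies on the perverse microsheaves of \cite{Wa,CKNS}. C\^ot\'e, Gammage and Hilburn \cite{CGH} applied \cite{GPS3} to hypertoric varieties in a similar spirit. Our sheaf model of link homology is a geometric version of the constructions in \cite{Su,MS,Ca}.

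Section~\ref{sec:var} describes the varieties and their Liouville structures. Section~\ref{sec:lag} places the Lagrangian in the core, and Section~\ref{sec:wall} studies the monodromy of a half-twist. We pass to sheaves in Section~\ref{sec:sheaf} and compare the two braid actions in Section~\ref{sec:compare}. Section~\ref{sec:KR} contains the algebraic computation and the proof of Theorem~\ref{main}. The last section notes what is left open. When $n=2$, references to \cite{M} stand for the corresponding statements in \cite{SS}.

\section{The relevant affine varieties}\label{sec:var}

Throughout, $m,n\geq2$, $N=mn$, $d=m(n-1)$, $G=GL(N,\C)$ and $R=\C[z]$.

\subsection{Matrix polynomials and quivers}
View $N\times N$ matrices as arrays of $n\times n$ blocks. Let $e$ have identity blocks just above the diagonal and zeros elsewhere. Let $\cS$ consist of the matrices $Y$ obtained from $e$ by placing arbitrary blocks $Y_1,\dots,Y_m$ in the first column. Such a $Y$ is multiplication by $z$ on $R^n/AR^n$, where
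\[
A(z)=z^m-Y_1z^{m-1}-\dots-Y_m .
\]
Let $\tau=(\lambda_1,\dots,\lambda_m,\mu_m,\dots,\mu_1)$ have distinct entries. Manolescu's variety $\cY_\tau\subset\cS$ consists of those $A$ which have corank $1$ at each $\lambda_j$ and corank $n-1$ at each $\mu_j$. (The trace condition in \cite{M} is removed by translating $z$.)

Take Hermitian spaces $V_j=V'_j=\C^j$ for $1\le j\le m$, and put $V=V_m=V_m'$. Consider tuples $\xi$ of linear maps
\[
a_j:V_j\rightleftarrows V_{j+1}:b_j,\qquad a'_j:V'_j\rightleftarrows V'_{j+1}:b'_j,\qquad w:V\rightleftarrows\C^n:v .
\]
Set $x=\lambda_m+a_{m-1}b_{m-1}$ and $y=\mu_m-a'_{m-1}b'_{m-1}$, and impose
\begin{equation}\label{moment}
b_ja_j-a_{j-1}b_{j-1}=\lambda_j-\lambda_{j+1},\quad b'_ja'_j-a'_{j-1}b'_{j-1}=\mu_{j+1}-\mu_j,\quad x-y=vw .
\end{equation}
These are the complex moment map equations for a quiver of type $A_{2m-1}$, with parameter $\zeta=(\tau_j-\tau_{j+1})_j$. Let $\cM_\tau$ be the hyper-K\"ahler quotient \cite{N1} with this complex parameter and real parameter zero. It has real dimension $4d$ and a holomorphic symplectic form $\Omega$. Its K\"ahler form is $\omega=-dd^c\rho$, where $\rho=\|\xi\|^2/4$. Let $\J_\theta$ be the complex structure with K\"ahler form $\re(\exp(-\ii\theta)\Omega)$. We normalize the $\J_\theta$-holomorphic symplectic form to have real part $\omega$. Finally, set
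\[
g(z)=1-w(z-y)^{-1}v .
\]

\begin{lemma}\label{quiver}
The formula $A(z)=\prod_j(z-\mu_j)\cdot g(z)$ defines an isomorphism $\cM_\tau\cong\cY_\tau$. It identifies $\det V$ with the tensor product of the thin eigenlines. The function $\rho$ and the form $\Omega$ on $\cY_\tau$ do not depend on the ordering of the $\lambda_j$.
\end{lemma}

\begin{proof}
By induction along the first leg of the quiver, $x$ has eigenvalues $\lambda_1,\dots,\lambda_m$ and each $b_ja_j$ is invertible. So $x$ determines this leg up to gauge equivalence: $V_j$ is the sum of the first $j$ eigenlines. The same applies to $y$ and the second leg. Since $\det g=\det(z-x)/\det(z-y)$, the polynomial $A$ lies in $\cY_\tau$. Conversely, given $A\in\cY_\tau$, the function $A/\prod(z-\mu_j)$ has simple poles with residues of rank one. Factoring the residues recovers $v$ and $w$ in an eigenbasis of $y$, uniquely up to the diagonal torus. The map $w$ takes $\ker(x-\lambda_j)$ isomorphically to $\ker A(\lambda_j)$, which gives the second claim.

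Exchanging $\lambda_i$ and $\lambda_{i+1}$ is realized by the reflection functor at $V_i$. This is a hyper-K\"ahler isometry \cite{N3} that keeps $x,y,v,w$. Let $u=(b_{i-1},a_i)$ and $u'=(-a_{i-1},b_i)$ be the maps out of and into $V_i$. Then $uu'=\zeta_ip$, where $p$ is an idempotent of rank $i$ on the $2i$-dimensional space $V_{i-1}\oplus V_{i+1}$. The reflection replaces $uu'$ by $\zeta_i(p-1)$ and keeps the other maps. By the Kempf--Ness theorem, $\rho$ is the minimum of $\|\xi\|^2/4$ on the complex gauge orbit. The minimum of $\|u\|^2+\|u'\|^2$ over $GL(V_i)$ is twice the trace norm of $uu'$. Since $p$ and $1-p$ have the same singular values, $\rho$ is preserved.
\end{proof}

\begin{lemma}\label{crit}
The critical points of $\rho$ on $\cM_\tau$ lie in $\{\rho\le c|\zeta|\}$, where $c$ depends only on $m$ and $n$.
\end{lemma}

\begin{proof}
Let $\mathfrak k$ be the Lie algebra of the compact gauge group. Let $\mathsf I_1,\mathsf I_2,\mathsf I_3$ be the standard complex structures, and $\zeta^1,\zeta^2,\zeta^3$ the values of their moment maps. The normal space to the level set at $\xi$ is the orthogonal sum of the spaces $\mathsf I_l\mathfrak k\xi$. At a critical point, $\xi$ lies in this sum. Its $l$th component has length $\sup_{\eta\in\mathfrak k}2|\langle\zeta^l,\eta\rangle|/\|\eta\xi\|$. So it suffices to show that
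\[
|\langle\zeta^l,\eta\rangle|\lesssim|\zeta|^{1/2}\|\eta\xi\| .
\]
Suppose first that $\eta$ is $\ii$ times an orthogonal projection. Then the left side is $\lesssim|\zeta|$. It also equals $\frac12|\langle \mathsf I_l\eta\xi,\xi\rangle|\le\frac12\|\eta\xi\|^2$, because $\eta$ acts on tuples with eigenvalues $0,\pm\ii$. The geometric mean of these two bounds is the desired one. A general $\eta$ is a sum of boundedly many terms $c_s\eta_s$. Here the $\eta_s$ are $\ii$ times spectral projections, and the $|c_s|$ are the gaps between consecutive elements of $\{0\}\cup\operatorname{spec}(-\ii\eta)$. Comparing matrix entries in an eigenbasis gives $\|c_s\eta_s\xi\|\le\|\eta\xi\|$.
\end{proof}

Thus $(\cM_\tau,-d^c\rho)$ is a family of Liouville manifolds. Fix an increasing real configuration $\tau^0$ with $\mu_j=-\lambda_j$, and put $M=\cM_{\tau^0}$. A braid $\beta$ in the thin eigenvalues has a monodromy $\phi_\beta$. This is an exact symplectomorphism of $M$, cylindrical at infinity and well defined up to isotopy. We write $\phi_i$ for the monodromy of the generator $s_i$. We grade Lagrangians using $\Omega^d$, and orient moduli spaces using the background class $st=n\,c_1(V)\bmod 2$. By Lemma~\ref{quiver}, this is the class chosen in \cite[Section 7.3]{M}.

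\subsection{Real configurations}
For a composition $\bk$ of $N$, let $X_\bk$ be the variety of flags $F$ in $\C^N$ with $\dim F_j/F_{j-1}=k_j$. Then $T^*X_\bk=\{(Y,F):YF_j\subset F_{j-1}\}$, with canonical one-form $\vartheta$ and proper moment map $\nu(Y,F)=Y$. Since $\dim\ker e=n$, we have:
\begin{equation}\label{forced}
\text{if $(e,F)\in T^*X_\bk$ then all $k_j\le n$, and $k_j=n$ forces $F_j=e^{-1}F_{j-1}$.}
\end{equation}
Put $X=X_{(1^m,(n-1)^m)}$ and $X_0=X_{(n^m)}=G/Q$, where $Q$ stabilizes the flag $(\ker e^j)_j$. Let $\mathfrak n$ be the nilradical of its Lie algebra. By \eqref{forced}, $\Ad_he\in\mathfrak n$ if and only if $h\in Q$. In $T^*X$ consider
\[
\tilde\cS=\nu^{-1}(\cS),\qquad\core=\nu^{-1}(e),\qquad\Lambda=\nu^{-1}(\mathfrak n),\qquad C_i=\{YF_{i+1}\subset F_{i-1}\}\quad(1\le i<m).
\]
The set $\Lambda$ is the union of the conormal bundles of the $Q$-orbits. The Spaltenstein variety $\core$ is connected, of pure complex dimension $d$.

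Let $P\subset G$ consist of the matrices with first block row $(1,0,\dots,0)$. Its Lie algebra $\mathfrak p$ is the annihilator of $T\cS$ under the trace form, and $[\mathfrak p,e]$ is a complement to $T\cS$. Hence the action map $P\times\tilde\cS\to T^*X$ is an isomorphism near $\{1\}\times\core$. In this chart,
\begin{equation}\label{chart}
\vartheta=\tr(e\,h^{-1}dh)+\vartheta|_{\tilde\cS},\qquad\Lambda=(P\cap Q)\times\core .
\end{equation}
Let $\gamma(t)=\operatorname{diag}(1,t^{-1},\dots,t^{1-m})\in P\cap Q$, so that $\Ad_{\gamma(t)}e=te$. Scaling the cotangent fibres by $t$ and acting by $\gamma(t)^{-1}$ defines a $\C^*$-action on $\tilde\cS$, which contracts it to $\core$. By \eqref{chart}, $d\vartheta$ is symplectic on $\tilde\cS$ near $\core$, and hence everywhere. The form $\vartheta|_{\tilde\cS}$ has weight one and vanishes on the Euler field. So $(\tilde\cS,\re\vartheta)$ is a Liouville manifold with core $\core$.

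The first part of the next lemma is due to Maffei \cite{Maf}. We include the explicit form that we need, following the lattice description of \cite{MV}.

\begin{lemma}\label{rotate}
With the complex structure $\J_0$ or its opposite, $M$ is $\C^*$-equivariantly isomorphic to $\tilde\cS$. The bundles $V_j$ correspond to $F_j$ for $j\le m$. After composing with an equivariant automorphism isotopic to the identity, the Liouville form of $M$ becomes $\re\vartheta$.
\end{lemma}

\begin{proof}
In this complex structure, $M$ parametrizes solutions of \eqref{moment} with all $\lambda_j=\mu_j=0$ which have no nonzero subrepresentation inside $\ker w$. Its Liouville form is $\re\vartheta_0$, where $\vartheta_0$ is the contraction of the holomorphic symplectic form with the Euler field of $\xi\mapsto t^{1/2}\xi$. None of this depends on the choice of increasing real configuration.

Stability makes the $a_j$ and $a_j'$ injective. So a point consists of $x,y,v,w$ with $x-y=vw$, together with two complete flags in $V$, strictly preserved by $x$ and by $y$ respectively. Stability says that $w(z-y)^{-1}:V\to\C[z^{\pm1}]^n$ is injective. Let $\cL$ be the sum of its image and $R^n$. Since $w(z-y)^{-1}=g\,w(z-x)^{-1}$, there are isomorphisms of $R$-modules $\cL/gR^n\cong(V,x)$ and $\cL/R^n\cong(V,y)$. The flags lift to chains $gR^n=\cL_0\subset\dots\subset\cL_m=\cL$ and $R^n=\cL'_0\subset\dots\subset\cL'_m=\cL$. With $A=z^mg$, the chain
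\[
AR^n=z^m\cL_0\subset\dots\subset z^m\cL_m\subset z^{m-1}\cL'_{m-1}\subset\dots\subset\cL'_0=R^n
\]
is a point of $\tilde\cS$. Conversely, such a chain determines $V=\cL\cap z^{-1}\C[z^{-1}]^n$, which is a complement in $\cL$ to both $gR^n$ and $R^n$. This recovers $x$, $y$ and the flags. The map $w$ is the coefficient of $z^{-1}$, and $v=1-g$. The construction is equivariant.

Put $\vartheta_s=(1-s)\vartheta_0+s\vartheta$ for $s\in\C$. The ratio $(d\vartheta_s)^d/(d\vartheta_0)^d$ is an invariant holomorphic function, so it is constant, and it is a polynomial in $s$. Choose a path from $0$ to $1$ avoiding its roots. The Moser vector field along this path is $\C^*$-invariant and therefore complete. Its flow carries $\vartheta_0$ to $\vartheta$.
\end{proof}

We identify $M$ with $\tilde\cS$. Let $\core_\alpha$, $\alpha\in\Pi$, be the irreducible components of $\core$, and put $\Pi_i=\{\alpha:\core_\alpha\subset C_i\}$. The automorphism in the lemma preserves each component. We will use the particular component
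\[
\core_\circ=\{F\in\core: F_{m+l}=e^{-l}F_{m-l}\text{ for }0\le l\le m\}.
\]
On $\core$ we have $g=1$, and $\core_\circ$ is the locus where $\cL_j=\cL'_j$ for all $j$. It is thus an $m$-fold iterated $\CP^{n-1}$-bundle, and so it is smooth and simply connected.

\begin{lemma}\label{unique}
Every component other than $\core_\circ$ lies in some $C_i$.
\end{lemma}

\begin{proof}
At a point of $\core$ outside all the $C_i$, the operator $z$ on $\cL/R^n\cong F_m$ has a single Jordan block. It then has only one invariant flag, so $\cL_j=\cL_j'$.
\end{proof}

\begin{lemma}\label{cocore}
For each $\alpha\in\Pi$ there is a Lagrangian disk $D_\alpha\subset M$, cylindrical at infinity, which meets $\core$ exactly once, transversely, at a generic point of $\core_\alpha$. If $\alpha\notin\Pi_i$, then $D_\alpha$ is disjoint from $C_i$.
\end{lemma}

\begin{proof}
Take a generic point of $\core_\alpha$. If the Liouville field vanishes there, then $\core_\alpha$ is fixed pointwise, and we use the unstable manifold of the point. Otherwise, take a small ball around the point in its level set of $\rho$. Since $\rho$ increases along the flow, the flow-out of this ball is an embedded symplectization. In it, $\core$ is the cylinder over a smooth Legendrian. Let $D_\alpha$ be the linking disk of that Legendrian \cite[Section 5.3]{GPS2}. Its cylindrical end avoids $\core$ and so escapes to infinity. In both cases $D_\alpha$ lies in the flow-out of a small neighbourhood of the point, and $C_i$ is closed and invariant under the flow.
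\end{proof}

\section{Parallel transport and the Lagrangians}\label{sec:lag}

\subsection{Changing the K\"ahler form}
By a \emph{potential} we mean an exhausting strictly plurisubharmonic function. Consider a smooth family of Stein manifolds with potentials over an interval. Locally on the interval there are arbitrarily large common regular values, and the corresponding sublevel sets form families of Liouville domains. So Moser's theorem, followed by the backward Liouville flow, extends a closed exact Lagrangian in one fibre to a smooth family of such Lagrangians. We call this a \emph{continuation}. The same argument with parameters shows that the result is unique up to isotopy and depends only on the homotopy class of the path.

Floer cohomology is constant along continuations \cite[Section 6.1]{M}, and the rescaled parallel transport $h_\beta$ is a continuation. The potentials on a given manifold form a convex set. We may therefore replace the potentials of \cite{M} by $\rho$, and $h_\beta$ by $\phi_\beta$.

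\begin{lemma}\label{inside}
Let $\varphi,\psi$ be potentials, and let $K\subset\{\varphi<c\}$ be a closed exact Lagrangian for $\psi$. Then its continuation to $\varphi$ can be chosen inside $\{\varphi<c\}$.
\end{lemma}

\begin{proof}
Choose a regular value $c'<c$ with $K\subset\{\varphi<c'\}$. Choose a convex increasing $f$ with $f\circ\varphi<\psi$ near $K$ and $f\circ\varphi>\psi$ on $\{\varphi\ge c'\}$. Let $\psi'$ be a regularized maximum of these two functions. The linear path from $\psi$ to $\psi'$ is constant near $K$. The one from $\psi'$ to $f\circ\varphi$ is constant on $\{\varphi\geq c'\}$, so its Moser isotopy is supported in $\{\varphi\le c'\}$. Along the path from $f\circ\varphi$ to $\varphi$, this sublevel set remains a Liouville domain.
\end{proof}

\subsection{A Lagrangian in the core}
Call $\tau$ \emph{symmetric} if $\mu_j=-\bar\lambda_j$ and $\re\lambda_j<0$ for all $j$. For such $\tau$, the map
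\[
(a,b,a',b',v,w)\mapsto(b'^*,a'^*,b^*,a^*,-w^*,-v^*)
\]
induces an antiholomorphic involution of $\cM_\tau$ that preserves $\rho$. (Compare \cite{CN}.) Let $L_\tau$ be the image of the set of fixed tuples.

A point of $L_\tau$ is a pair $(x,v)$, up to $U(V)$, where $x$ has eigenvalues $\lambda_j$ and $x+x^*=-vv^*$. Indeed, given such a pair, solve the real moment map equations on the first leg and define the rest by symmetry. The real equation at $V$ then holds automatically. If we take $x$ upper triangular, the relation $x+x^*=-vv^*$ determines $x$ from $v$, and says that the $j$th row of $v$ has squared length $-2\re\lambda_j$. Hence $L_\tau\cong(\CP^{n-1})^m$. It is a component of the fixed locus, so it is Lagrangian. Put $L=L_{\tau^0}$.

\begin{proposition}\label{lagr}
The Lagrangian $L$ is an irreducible component of $\core$. There are integers $c_1,c_2$, depending only on $m$ and $n$, such that for every $\beta\in Br_m$ with closure $\kappa$,
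\[
\krs^*(\kappa)\cong HF^{*+c_1\wri(\beta)+c_2}(L,\phi_\beta L).
\]
\end{proposition}

\begin{proof}
The gradient flow of $\rho$ commutes with the involution, so it preserves the compact set $L$. Hence $L\subset\core$. Since $L$ is a closed connected manifold of the same dimension as $\core$, it is one irreducible component.

Draw the standard matching $\mathfrak m_0$ with concentric semicircles. Shrink the $j$th one symmetrically to its highest point $z_j$. This gives a path of symmetric configurations $\tau$. Along it, $L_{\mathfrak m_0}$ continues to the Lagrangian of the shrunken matching. Near the end of the path, that Lagrangian is an iterated vanishing projective space at the point $A_*=\prod_j(z-z_j)\in\cS$; see \cite[Section 7.2]{M}. So it lies in an arbitrarily small neighbourhood of $A_*$. The same is true of $L_\tau$, because $v\to0$.

By the implicit function theorem, each $A$ near $A_*$ has a unique right factor $z-B_j$ with $B_j$ near the scalar matrix $z_j$. The matrices $B_1,\dots,B_m$ are local coordinates on $\cS$. In these coordinates $\cY_\tau$ is the product of the orbits with eigenvalues $\lambda_j,\mu_j,\dots,\mu_j$. Extend $\sum\|B_j-z_j\|^2$ from a neighbourhood of $A_*$ to a potential $\varphi$ on $\cS$, by taking a regularized maximum with a steep quadratic function. In a small sublevel set, the only critical points of $\varphi|_{\cY_\tau}$ are the tuples of normal matrices. They form a Lagrangian minimum $K\cong(\CP^{n-1})^m$, and $st|_K=w_2(K)$.

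By Lemma~\ref{inside} and the backward Liouville flow, both Lagrangians continue into a Weinstein neighbourhood of $K$. A closed exact Lagrangian with vanishing Maslov class in the cotangent bundle of a closed simply connected manifold is isomorphic, up to shift, to the zero section in the Fukaya category over $\Z$ \cite{FSS,Ab}. So the two continuations are isomorphic up to shift, and they have the same Floer cohomology with any third Lagrangian. Applying this in each argument in turn, we may replace $L_{\mathfrak m_0}$ by $L$.

Finally, the fibres have $H^1=0$. So two fibrewise complex volume forms differ up to homotopy by a class in $H^1(Br_m;\Z)$. The resulting gradings differ by a multiple of the writhe.
\end{proof}

\section{Two thin eigenvalues coincide}\label{sec:wall}

Fix $1\le i<m$. We may compute $\phi_i$ along the path
\[
\lambda_{i+1}-\lambda_i=t=r\exp(\ii\theta),\qquad 0\le\theta\le\pi,
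\]
where $r$ is small, and $\lambda_i+\lambda_{i+1}$ and the other eigenvalues are fixed. Write $\cM_t$ for the corresponding quotients, including $t=0$. The space $\cM_0$ is the union of its free locus and a hyper-K\"ahler manifold $Z$. The latter is the quiver variety in which $\dim V_i$ is lowered by one. (Lowering it further gives the empty set.)

In the complex structure $\J_\theta$, the quotients $\cM_t$ and $\cM_0$ have the same complex parameter and differ only in their stability parameters. For $\theta=0,\pi$, the parameter of $\cM_0$ is on a wall of the chamber of $\cM_t$. For other $\theta$, the complex parameter is orthogonal to no positive root except the $i$th simple one, so every representation is semistable for $\cM_0$. In either case we get a projective $\J_\theta$-holomorphic map $q_t:\cM_t\to\cM_0$. It has the following standard properties \cite{N1,N2,N3}.

\begin{enumerate}
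\item[(Q1)] Over the free locus, $q_t$ is an isomorphism of holomorphic symplectic manifolds. There $q_t^{-1}$ converges smoothly to the identity as $t\to0$.
\item[(Q2)] The set $C(t)=q_t^{-1}(Z)$ consists of the representations with the simple representation at $V_i$ as a quotient. It is a $\CP^1$-bundle over $Z$, varying smoothly with $\theta$, on which the holomorphic symplectic form is pulled back from $Z$. We have $H^1(C(t);\R)=0$. Also $C(r)=M\cap C_i$, and its fibres are obtained by varying $F_i$.
\item[(Q3)] Under the reflection isomorphism $\cM_{-r}\cong\cM_r=M$, we have $q_{-r}=q_r$. Indeed, in the complex structure $\J_0$ the reflection keeps $uu'$ and all maps not incident to $V_i$.
\end{enumerate}

Let $\cW(M)$ be the wrapped Fukaya category. We use the following form of the generation theorem \cite[Theorem 1.14 and its proof]{GPS2}; see also \cite{BC}. Suppose an exact cylindrical Lagrangian meets $\core$ transversely at smooth points. Then it is an iterated cone of the $D_\alpha$, with one term for each intersection point. Each term is graded so that its intersection with $\core$ has the same index as the given point.

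\begin{proposition}\label{mono}
There is a sign $\varepsilon=\pm1$, independent of $m$ and $i$, such that the following hold in $\cW(M)$.
\begin{enumerate}
\item If $\alpha\notin\Pi_i$, then $\phi_i^{-1}D_\alpha\cong D_\alpha$.
\item If $\alpha\in\Pi_i$, then $\phi_i^{-1}D_\alpha$ is an iterated cone of one copy of $D_\alpha[-\varepsilon]$ and of shifts of objects $D_{\alpha'}$ with $\alpha'\notin\Pi_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The Lagrangian $q_r(D_\alpha)$ is independent of $r$, cylindrical at infinity, and contained in the free locus of $\cM_0$. Fix a large $c$, and consider the disks $q_t^{-1}q_r(D_\alpha)\cap\{\rho\le c\}$. By Lemma~\ref{crit}, they lie in a family of Liouville domains. By (Q1), for small $r$ they are Lagrangian and $C^\infty$-close to a fixed disk with Legendrian boundary. A small perturbation, trivial at $\theta=0,\pi$, makes all their boundaries Legendrian. By (Q3), this family begins and ends at $D_\alpha$. The phase is nearly constant along the family, so the grading is also preserved.

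(2) Choose a smooth family of diffeomorphisms $j_\theta:C(r)\to C(t)$ over $Z$, with $j_0=\id$. By (Q2), $j_\theta^*\omega$ is independent of $\theta$. Trivialize the family of Liouville manifolds, so that $j_\theta$ becomes an isotopy in $M$. The contraction of its velocity with $\omega$ restricts to a closed, hence exact, one-form on $C(r)$. So on any compact set, $j_\theta$ extends to a compactly supported Hamiltonian isotopy of $M$. We may therefore choose $\phi_i$ to agree with $j_\pi$ on a neighbourhood of $\core\cap C_i$ in $C(r)$.

By (Q3), $j_\pi$ preserves each fibre of $q_r$. The components $\core_{\alpha'}$ with $\alpha'\in\Pi_i$ are unions of such fibres, so $\phi_i$ preserves each of them. Hence $\phi_i^{-1}D_\alpha$ meets their union exactly once, transversely, on $\core_\alpha$. After a small perturbation, all its intersections with $\core$ are transverse and generic, and the remaining ones lie on components outside $\Pi_i$.

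It remains to show that $\phi_i$ shifts the grading of $\core_\alpha$ by a universal sign. Take a smooth point of $\core_\alpha$, and let $\ell\subset TZ$ be the image of its tangent space. This is a $\J_0$-complex Lagrangian subspace. At time $\theta$, the tangent space has been carried to the preimage of $\ell$ in $TC(t)$. Split $T\cM_t$ into the quaternionic line spanned by the fibre of $q_t$ and its orthogonal complement $W$. The fibre is a $\J_\theta$-complex curve, so $\Omega$ has phase $\theta$ on it. The map $dq_t:W\to TZ$ preserves $\J_\theta$ and its holomorphic symplectic form. The hyper-K\"ahler structures on a vector space compatible with these data form a contractible set. For $\theta=0,\pi$, the squared phase of $\ell$ is $1$ for all of them. So the total change in the phase of $\ell$ can be computed in $TZ$, where it is zero. Altogether the phase changes by $\pi$, which is a shift of the grading by one.
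\end{proof}

\begin{corollary}\label{which}
We have $L=\core_\circ$.
\end{corollary}

\begin{proof}
Otherwise $L\subset C_i$ for some $i$, by Lemma~\ref{unique}. By the preceding proof we can arrange that $\phi_iL=L$, so $HF(L,\phi_iL)$ has rank $n^m$. But the closure of $s_i$ is the unlink with $m-1$ components. Its invariant has rank $n^{m-1}$ by \cite{M}, contradicting Proposition~\ref{lagr}.
\end{proof}

\section{Microlocal sheaves}\label{sec:sheaf}

Fix a prime $p$. The coefficient ring $\Bbbk$ is $\Z_p$ or $\mathbb F_p$, and all constructions commute with reduction modulo $p$. Functors on sheaves are derived. We write $SS$ for microsupport \cite{KS}, and $\mu sh_\Lambda$ for the sheaf of categories of microsheaves supported on $\Lambda$. Its sheaf of morphisms is $\mu hom$.

Let $\cD$ be the category of sections of $\mu sh_\Lambda$ near $\core$ with perfect microstalks. Let $\ms_\alpha:\cD\to D^b(\Bbbk)$ be the microstalk at a generic point of $\core_\alpha$, normalized so that perverse sheaves have microstalks in degree zero. By involutivity, the support of an object is the union of the components on which its microstalk is nonzero.

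\subsection{The Fukaya category}
We use \cite[Theorem 1.4]{GPS3} in the following form. Let $W$ be an analytic Liouville manifold with subanalytic isotropic core, and suppose it has a cocore, as in Lemma~\ref{cocore}, for every component of the smooth locus of the core. Embed $W\times T^*\R^k$ analytically as a Liouville hypersurface in a cosphere bundle. Then modules over $\cW(W)$ are equivalent to microsheaves on the product of the core with $\R^k$, and the cocores corepresent the microstalks. The grading and background class are those of the polarization by cotangent fibres. We choose the sign of the Liouville form so that no opposite category appears \cite[Remark 1.2]{GPS3}. This is harmless here, since $-1\in\C^*$ reverses $\vartheta$ on $\tilde\cS$.

\begin{proposition}\label{GPS}
The category $\cD$ is equivalent to the category of modules over $\cW(M)$ with perfect values on the $D_\alpha$. For suitable gradings of the $D_\alpha$, we have $\ms_\alpha=\Hom^*(D_\alpha,-)$.
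\end{proposition}

\begin{proof}
In \eqref{chart}, the first factor is an exact symplectic manifold with nonzero Liouville field, and $P\cap Q$ is a conic Lagrangian in it. By the Darboux theorem, it is locally the symplectization of $J^1\R^k$, with $P\cap Q$ the cone on the zero section. This gives the required embedding in $S^*X$, and the product $\R^k\times\core$ is an open part of the Legendrian defined by $\Lambda$.

The grading is unique up to homotopy, since $H^1(M)=0$. The background class is $w_2(TX)$. Writing $E_j=F_j/F_{j-1}$ and using $\sum c_1(E_j)=0$, we have modulo $2$
\[
c_1(TX)\equiv\sum_j(N-k_j)c_1(E_j)\equiv c_1(F_m)+(n-1)c_1(\C^N/F_m)\equiv n\,c_1(F_m).
\]
By Lemma~\ref{rotate}, this is $st$.
\end{proof}

In particular, $\phi_\beta$ induces an autoequivalence $\Phi_\beta$ of $\cD$. The Lagrangian $L$ is an object of $\cD$ with microstalk $\Bbbk$ on $\core_\circ$ and zero elsewhere. Microsheaves supported on the smooth component $\core_\circ$ are the tensor products of $L$ with locally constant complexes. Since $\core_\circ$ is simply connected,
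\begin{equation}\label{Lunique}
\text{$L$ is determined up to isomorphism by its microstalks.}
\end{equation}

\subsection{Global representatives}
For any $\bk$, consider the $\R$-constructible complexes $\cF$ on $X_\bk$ such that $\nu(SS\,\cF)\subset\mathfrak n$ in a neighbourhood of $e$. Let $\cG_\bk$ be the Verdier quotient of this category by the objects with $e\notin\nu(SS\,\cF)$. For a projection $\pi$ between flag varieties, neither $\pi^*$ nor $\pi_*$ enlarges $\nu(SS\,\cF)$. So these functors and their adjunctions descend to the categories $\cG_\bk$.

\begin{proposition}\label{global}
The microlocalization functor from $\cG_\bk$ to microsheaves near $\nu^{-1}(e)$ is fully faithful. For $X_\bk=X$, it is an equivalence with $\cD$.
\end{proposition}

\begin{proof}
The functor kills no nonzero object, and a full triangulated functor with this property is faithful. To prove fullness we adapt the proof of \cite[Theorem 6.1.2]{KS}, replacing translations by the action of $G$.

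Let $\mathrm{act},\mathrm{pr}:G\times X_\bk\to X_\bk$ be the action and the projection. For a sheaf $\cK$ on $G$, put $\cK*\cF=\mathrm{act}_!(\cK\boxtimes\cF)$. Then $\Hom(\cK*\cF,\cF')=\Hom(\cK,\mathcal H)$, where $\mathcal H$ is the direct image on $G$ of $\mathcal Hom(\mathrm{pr}^*\cF,\mathrm{act}^!\cF')$. The map $(\mathrm{act},\mathrm{pr})$ is a submersion taking $\{1\}\times X_\bk$ isomorphically to the diagonal. So by \cite[Propositions 4.3.4 and 4.3.5]{KS}, the microlocalization of $\mathcal H$ at $1\in G$ is $\nu_*\mu hom(\cF,\cF')$. Taking the stalk at $e$ and using \cite[Theorem 4.3.2]{KS}, we get
\begin{equation}\label{colim}
H^0\bigl(\nu^{-1}(e),\mu hom(\cF,\cF')\bigr)=\varinjlim\Hom(\Bbbk_{\Sigma\cap U}*\cF,\cF').
\end{equation}
Here $U$ runs over small open balls about $1$. The set $\Sigma$ is, near $1$, the exponential of a closed convex polyhedral cone on which $\re\tr(e\,\cdot)$ is positive away from the origin. The natural map from $\Hom(\cF,\cF')$ is induced by $\Bbbk_{\Sigma\cap U}\to\Bbbk_{\{1\}}$.

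We claim that $\Bbbk_{\Sigma\cap U}*\cF\to\cF$ is invertible in $\cG_\bk$ for small $U$. Its fibre is $\cK*\cF$, where $\cK=\Bbbk_{(\Sigma\cap U)\setminus\{1\}}$. If $e\in\nu(SS(\cK*\cF))$, then $SS(\cK)$ contains the right translate of $e$ at some $h\in \Sigma\cap\overline U$ with $\Ad_h^{-1}e\in\nu(SS\,\cF)$. For small $U$ this gives $\Ad_h^{-1}e\in\mathfrak n$, so $h\in Q$. Since $e$ annihilates the Lie algebra of $Q$, we have $Q\cap \Sigma\cap\overline U=\{1\}$. But $(1,e)\notin SS(\cK)$, because $e$ is interior to the polar cone. This proves the claim.

Now take a class in \eqref{colim}, represented by $\Bbbk_{\Sigma\cap U}*\cF\to\cF'$. Form the homotopy pushout $\cF\to\cF''\leftarrow\cF'$. The second arrow is invertible in $\cG_\bk$. By naturality of \eqref{colim} in $\cF'$, this roof maps to the given class.

Essential surjectivity is the antimicrolocalization theorem of Nadler and Shende \cite[Section 7]{NS}; see also \cite[Section 7]{GPS3} and \cite[Theorem 4.47]{KuL}. It represents any microsheaf on $\R^k\times\core$ by a sheaf microsupported on a subanalytic double of this Legendrian. The double agrees with $\Lambda$ near $\core$. The sheaf vanishes away from a neighbourhood of the front, so it has perfect stalks when the microstalks are perfect.
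\end{proof}

\begin{lemma}\label{tstr}
For $\Bbbk=\mathbb F_p$, there is a bounded $t$-structure on $\cD$ for which all $\ms_\alpha$ are $t$-exact.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5]{CKNS}, which extends \cite{Wa}, the degrees of microstalks define a $t$-structure on the sections of $\mu sh_\Lambda$ over any open set invariant under complex scaling of the fibres. (This assertion is local on $X$, so it does not depend on the background class.) It therefore applies to germs along $\nu^{-1}(\C^*e)=\gamma(\C^*)\core\cong\C^*\times\core$.

The group $\gamma(\C^*)\subset Q$ acts on $X$ preserving $\Lambda$. So the restriction of $\mu sh_\Lambda$ to $\C^*\times\core$ is pulled back from $\core$, and every object of $\cD$ has an extension that is constant along $\C^*$. We obtain truncations by extending, truncating and restricting. The morphism groups between two extensions are those in $\cD$ tensored with $H^*(\C^*)$, which gives the required orthogonality.
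\end{proof}

Let $\pi_i$ be the $\CP^1$-bundle on $X$ that forgets $F_i$. The familiar braid functors
\begin{equation}\label{Ti}
T_i=\operatorname{Cone}(\pi_i^*\pi_{i*}\to\id),\qquad T_i^{-1}=\operatorname{Cone}(\id\to\pi_i^!\pi_{i*})[-1]
\end{equation}
are mutually inverse. By Proposition~\ref{global}, they act on $\cD$.

\section{Comparing the two braid actions}\label{sec:compare}

We work over $\mathbb F_p$ until Corollary~\ref{same}. For $\cF\in\cD$, let $\chi(\cF)\in\Z^\Pi$ be the vector of Euler characteristics of its microstalks. Let $\cD_i$ consist of the objects with $\ms_\alpha\cF=0$ for all $\alpha\notin\Pi_i$.

\begin{definition}
An exact autoequivalence $\Phi$ of $\cD$ has \emph{type} $(i,k)$ if:
\begin{enumerate}
\item[(a)] $\ms_\alpha\Phi\cF\cong\ms_\alpha\cF$ for all $\cF$ and all $\alpha\notin\Pi_i$;
\item[(b)] $\ms_\alpha\Phi\cF\cong\ms_\alpha\cF[k]$ for all $\cF\in\cD_i$ and all $\alpha\in\Pi_i$;
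\item[(c)] $\chi(\Phi\cF)=U\chi(\cF)$ for all $\cF$, where $U$ is a matrix that acts by $(-1)^k$ on $\Z^{\Pi_i}$ and by the identity on $\Z^\Pi/\Z^{\Pi_i}$.
\end{enumerate}
It is \emph{neutral} if $\ms_\alpha\Phi\cF\cong\ms_\alpha\cF$ for all $\cF$ and all $\alpha$.
\end{definition}

For fixed $i$, the integer $k$ is additive under composition and changes sign under inversion. A neutral functor has type $(i,0)$ for every $i$. The following converse is the key point.

\begin{lemma}\label{neutral}
An autoequivalence of type $(i,0)$ is neutral.
\end{lemma}

\begin{proof}
By (a) and (b), both $\Phi$ and $\Phi^{-1}$ preserve the intersection of $\cD_i$ with the heart. Let $\cF$ be in the heart. By (a), $H^j(\Phi\cF)\in\cD_i$ for $j\neq0$. Suppose the lowest nonzero cohomology object $\mathcal E$ of $\Phi\cF$ is in degree $j<0$. Applying $\Phi^{-1}$ to the map $\mathcal E[-j]\to\Phi\cF$ gives a nonzero element of $\Hom(\Phi^{-1}\mathcal E,\cF[j])$. This is impossible, since both objects are in the heart. The same argument with the highest cohomology object excludes positive degrees. So $\Phi$ is $t$-exact, and likewise $\Phi^{-1}$.

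By (c), $(U-1)^2=0$. Hence
\[
\chi(\Phi^l\cF)=\chi(\cF)+l\,(U-1)\chi(\cF)\qquad\text{for all }l\in\Z .
\]
For $\cF$ in the heart, all these vectors have nonnegative entries. Therefore $\chi(\Phi\cF)=\chi(\cF)$. The claim for general $\cF$ follows from the $t$-exactness of $\Phi$ and of the $\ms_\alpha$.
\end{proof}

\begin{proposition}\label{types}
The functor $\Phi_{s_i}$ has type $(i,\varepsilon)$, and $T_i$ has type $(i,-1)$.
\end{proposition}

\begin{proof}
We have $\ms_\alpha\Phi_{s_i}=\Hom^*(\phi_i^{-1}D_\alpha,-)$, so the first claim follows from Proposition~\ref{mono}.

For $T_i$, write $\pi=\pi_i$. Property (a) holds because $SS(\pi^*\pi_*\cF)\subset C_i$. For (b), let $\cF\in\cD_i$ and $\alpha\in\Pi_i$, and take a generic $\CP^1$-fibre of $\core_\alpha$. Near this fibre, $SS(\cF)$ is contained in the pullback of a smooth Lagrangian germ from the base of $\pi$. Let $\mathcal E$ be a simple sheaf along that germ. Then $\mu hom(\pi^*\mathcal E,\cF)$ is locally constant on the fibre, with stalk $\ms_\alpha\cF$ for a suitable normalization of $\mathcal E$. By the direct image formula for $\mu hom$ \cite[Section 4.4]{KS}, its cohomology over the fibre is $\ms_\alpha(\pi^*\pi_*\cF)$. The counit induces restriction to a point. Therefore
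\[
\ms_\alpha T_i\cF\cong H^*_c(\C;\ms_\alpha\cF)[1]=\ms_\alpha\cF[-1].
\]

For (c), the entries of $\chi(\cF)$ are the multiplicities of the characteristic cycle of $\cF$ near $\core$. The functors $\pi_*$ and $\pi^*$ induce linear operations on Lagrangian cycles \cite[Sections 9.4 and 9.7]{KS}, and these are local over the target of $\nu$. The operator $\pi^*\pi_*$ takes values in cycles supported on $C_i$. On such cycles it is multiplication by $\chi(\CP^1)=2$. So we can take $U=1-\pi^*\pi_*$.
\end{proof}

Given a braid word $\beta$, let $T_\beta$ be the product obtained by substituting $T_i^{-\varepsilon}$ for $s_i$.

\begin{corollary}\label{same}
Over $\Z_p$, we have $\Phi_\beta L\cong T_\beta L$ for every $\beta$.
\end{corollary}

\begin{proof}
Over $\mathbb F_p$, suppose $\Psi$ is neutral. Then $\Phi_{s_i}^{\mp1}\Psi T_i^{\mp\varepsilon}$ has type $(i,0)$, so it is neutral by Lemma~\ref{neutral}. By induction on the length of the word, $\Phi_\beta^{-1}T_\beta$ is neutral. Now consider $\Phi_\beta^{-1}T_\beta L$ over $\Z_p$. Its microstalks are perfect complexes whose reductions modulo $p$ are $\mathbb F_p$ on $\core_\circ$ and zero elsewhere. By Nakayama's lemma they are those of $L$, and \eqref{Lunique} applies.
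\end{proof}

\section{Khovanov--Rozansky homology}\label{sec:KR}

In this section $\Bbbk=\Z_p$. A subscript $\cG$ on $\Hom$ refers to the categories $\cG_\bk$. Without a subscript, morphisms are those of sheaves.

\subsection{Ladders}
We recall the skew Howe description of $\kr_{(n)}$ \cite{Ca,QR,MW}. Let $\mathcal U$ be the categorified quantum group of $\mathfrak{gl}(2m)$ over $\Z$, with divided powers. Its objects are weights $\bk\in\Z^{2m}$, and its $1$-morphisms are drawn as ladders. A link diagram gives a complex of \emph{closed} ladders, meaning endomorphisms of the weight $(n^m,0^m)$.

Call a $1$-morphism \emph{negligible} if it is a summand of a sum of ladders passing through weights with an entry outside $[0,n]$. Use the commutator relations to make the raising operators act first. This shows that every closed ladder is a summand of a sum of shifts of the identity and of negligible terms. Modulo negligible terms and positive degree endomorphisms of the identity, closed ladders thus become graded free abelian groups. The complex of a link becomes its integral $\mathfrak{sl}(n)$ complex.

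The $2$-category $\mathcal U$ acts on sheaves on the varieties $X_\bk$ by $G$-equivariant kernels \cite[Section 6]{KL}, \cite{We}. A rung acts, up to shift, by pulling back to the common refinement of two flag types and pushing forward. The internal degree becomes the cohomological degree. This action is defined over $\Z$. Indeed, the generating $2$-morphisms are Chern classes, restriction maps and Gysin maps. The relations can be checked rationally, since morphism groups between these parity kernels are torsion free.

Call a sheaf \emph{negligible} if $\nu(SS)$ is disjoint from the orbit of $e$. By \eqref{forced}, negligible $1$-morphisms take all sheaves to negligible ones. By the Krull--Schmidt property, the kernel of a closed ladder is a direct sum of shifts of the identity and a negligible kernel. Let $\delta$ be the skyscraper at the base point of $X_0$, so that $\Hom^*_\cG(\delta,\delta)=\Z_p$. We conclude:
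\begin{equation}\label{eval}
\parbox{0.85\textwidth}{any additive graded functor that sends $\delta$ to $\Z_p$ and kills negligible sheaves, applied to the objects $W\delta$ for closed ladders $W$, computes the $\mathfrak{sl}(n)$ complex tensored with $\Z_p$.}
\end{equation}

Let $\Theta$ be the ladder of $m$ nested cups, a functor from sheaves on $X_0$ to sheaves on $X$. We ignore zero labels, which do not change the flag variety. Then $\Theta$ is a composite of $m$ stages
\[
(1^j,(n-1)^j,n^{m-j})\longrightarrow(1^{j+1},(n-1)^{j+1},n^{m-j-1}).
\]
Each stage moves one label $n$ to the left by $j$ rungs $(n-1,n)\to(n,n-1)$, and then splits it as $(1,n-1)$. The right adjoint $\Theta^R$ is the ladder of nested caps. By the commutator relation, each exchange followed by its right adjoint is the identity modulo negligible terms. Each splitting is a pullback along a $\CP^{n-1}$-bundle. Hence
\begin{equation}\label{cups}
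\Theta^R\Theta\cong\id\otimes H^*\bigl((\CP^{n-1})^m\bigr)\oplus(\text{negligible}).
\end{equation}

\begin{lemma}\label{cupL}
Up to shift, $\Theta\delta\cong L$ in $\cD$.
\end{lemma}

\begin{proof}
We claim that after $j$ stages, every point $(e,F)$ of the microsupport satisfies $F_{j+l}=e^{-l}F_{j-l}$ for $0\le l\le j$. By \eqref{forced}, the exchanges in the next stage turn the flag into
\[
F_0\subset\dots\subset F_j\subset e^{-1}F_j\subset\dots\subset e^{-1}F_{2j}\subset\cdots.
\]
The splitting then inserts a subspace between $F_j$ and $e^{-1}F_j$. This proves the claim by induction. So $\Theta\delta$ is supported on $\core_\circ$, and it is the tensor product of $L$ with a locally constant complex.

Reduce modulo $p$. The cohomology sheaves of this complex are constant. If the lowest and highest ones are in degrees $j\le j'$, with ranks $r$ and $r'$, then the lowest endomorphism group is in degree $j-j'$ and has dimension $rr'$. By \eqref{cups}, $j=j'$ and $r=1$. Nakayama's lemma and \eqref{Lunique} finish the proof.
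\end{proof}

Each functor in \eqref{Ti} is the cone of a two-term complex of ladders. These complexes are, up to shifts, the ones assigned to the two kinds of crossing. Let $\cK_\beta$ be their product along the word $\beta$, applied to $\Theta\delta$. It is a complex of parity sheaves on $X$. By \eqref{eval}, $\Theta^R\cK_\beta$ computes the $\mathfrak{sl}(n)$ homology of the closure of $\beta$ or of its mirror. Which of the two occurs depends only on $\varepsilon$.

\subsection{Formality}
The object $T_\beta\Theta\delta$ is an iterated cone of the terms of $\cK_\beta$. This gives a spectral sequence starting from link homology. We must show that it has neither higher differentials nor extension problems.

Fix a Borel subgroup $B\subset Q$, and consider $B$-constructible sheaves. The functors $\pi^*$ and $\pi_*$ between flag varieties preserve parity sheaves. For bounded complexes $\cK,\cK'$ of parity sheaves, let $\Hom^{i,j}(\cK,\cK')$ be the group of homotopy classes of chain maps that raise the complex degree by $i$ and the sheaf degree by $j$. We use the following results of Achar and Riche \cite[Sections 3--5]{AR}. They hold over $\Z_p$ for every $p$, because all primes are good for $GL(N)$.

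\begin{enumerate}
\item[(F1)] On each $X_\bk$, the homotopy category of parity sheaves is the bounded derived category of an abelian category of \emph{mixed perverse sheaves}, which has enough projectives. The heart is stable under the shifts of bidegree $(i,-i)$. Smooth pullback is $t$-exact up to shift.
\item[(F2)] The category $D^b_{(B)}(G/B)$ is equivalent to the category of twisted complexes over the graded category of parity sheaves, taken with zero differential. In particular, there is a totalization functor $\Tot$ with
\[
\Hom^k(\Tot\cK,\Tot\cK')=\bigoplus_{i+j=k}\Hom^{i,j}(\cK,\cK').
\]
\item[(F3)] The category $D^b_{(B)}(G/B)$ is the bounded derived category of its perverse heart. Every projective perverse sheaf is the totalization of a projective mixed perverse sheaf.
\end{enumerate}
We normalize the equivalence in (F2) to be the identity on parity sheaves. This does not affect (F3), since an autoequivalence of the parity category that fixes isomorphism classes preserves the mixed standard and costandard objects.

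Say that $\cF$ is \emph{built from} $\cK$ if it has a finite filtration with successive cones $\cK^i[-i]$, whose connecting maps are the differentials of $\cK$. This relation is preserved by exact functors that preserve parity sheaves. Call $\cK$ \emph{rigid} if $\Hom^{i,j}(\cK,\cK)=0$ whenever $i+j=1$.

\begin{lemma}\label{strict}
On $G/B$, if $\cF$ is built from a rigid complex $\cK$, then $\cF\cong\Tot\cK$.
\end{lemma}

\begin{proof}
By (F2), $\cF$ is a twisted complex with differential $\partial_1+\partial_2+\cdots$. Here $\partial_1$ is the differential of $\cK$, and $\partial_l$ has bidegree $(l,1-l)$. Let $l\geq2$ be minimal with $\partial_l\ne0$. Then $\partial_l$ is a chain map, so by rigidity it is the boundary of some $h$ of bidegree $(l-1,1-l)$. Conjugation by $1\pm h$ removes $\partial_l$ and otherwise changes only later terms. The process terminates because $\cK$ is bounded.
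\end{proof}

\begin{proposition}\label{degen}
The graded module $\Hom^*_\cG(\Theta\delta,T_\beta\Theta\delta)$ is isomorphic to the cohomology of the complex $\Hom^*_\cG(\delta,\Theta^R\cK_\beta)$, with its total grading.
\end{proposition}

\begin{proof}
Let $\varpi:G/B\to X$ and $\varpi_0:G/B\to X_0$ be the projections. We have $\varpi_*\varpi^*\cong\id\otimes H$, where $H$ is the cohomology of the fibre, a free module in even degrees.

\emph{Step 1: representing the microstalk.} Consider the microstalk at a generic covector conormal to $Q/B\subset G/B$. It is $t$-exact \cite[Section 10.3]{KS}, so by (F3) it is represented by a projective perverse sheaf. That sheaf is the totalization of a mixed projective. Push both forward by $\varpi_0$ and shift suitably. We obtain a sheaf $\cP$ on $X_0$, built from a complex $\cP^\bullet$, with
\begin{equation}\label{rep}
\Hom^*(\cP,\cF)\cong\Hom^*_\cG(\delta,\cF)\qquad\text{for $Q$-constructible }\cF.
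\end{equation}
Indeed, by Proposition~\ref{global} the right side is the microstalk at $e$, and $Qe$ is dense in $\mathfrak n$.

By adjunction and (F2), for each parity sheaf $\cF$ on $X_0$ the group $\Hom^{*,*}(\cP^\bullet,\cF)$ totalizes to the chosen microstalk of $\varpi_0^!\cF$. It therefore vanishes if $\cF$ is negligible. For $\cF=\delta$ it is $\Z_p$, and we may place it in bidegree $(0,0)$.

Up to shift, $\varpi_{0*}$ is left adjoint to a $t$-exact functor. So by (F1), $\cP^\bullet$ is a shift of a mixed projective, and
\begin{equation}\label{proj}
\Hom^{i,j}(\cP^\bullet,\cP^\bullet)=0\qquad\text{unless }i+j=0 .
\end{equation}

\emph{Step 2: rigidity.} By adjunction, \eqref{cups} and the vanishing on negligible sheaves,
\[
\Hom^{*,*}(\varpi^*\Theta\cP^\bullet,\varpi^*\Theta\cP^\bullet)\cong\Hom^{*,*}(\cP^\bullet,\cP^\bullet)\otimes H^*\bigl((\CP^{n-1})^m\bigr)\otimes H .
\]
By \eqref{proj}, this lies in even total degrees. So $\varpi^*\Theta\cP^\bullet$ is rigid. The crossing complexes are invertible up to homotopy, so
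\[
\Hom^{*,*}(\varpi^*\cK_\beta,\varpi^*\cK_\beta)\cong\Hom^*(\Theta\delta,\Theta\delta)\otimes H .
\]
This is even by parity, so $\varpi^*\cK_\beta$ is rigid too. Lemma~\ref{strict} now gives
\[
\varpi^*\Theta\cP\cong\Tot(\varpi^*\Theta\cP^\bullet),\qquad\varpi^*T_\beta\Theta\delta\cong\Tot(\varpi^*\cK_\beta).
\]

\emph{Step 3: the computation.} Using \eqref{rep}, adjunction and (F2), we find, with total gradings,
\begin{align*}
\Hom^*_\cG(\Theta\delta,T_\beta\Theta\delta)\otimes H
&\cong\Hom^*(\varpi^*\Theta\cP,\varpi^*T_\beta\Theta\delta)\\
&\cong\Hom^{*,*}(\varpi^*\Theta\cP^\bullet,\varpi^*\cK_\beta)\\
&\cong\Hom^{*,*}(\cP^\bullet,\Theta^R\cK_\beta)\otimes H .
\end{align*}
We cancel $H$ by the structure theorem for finitely generated $\Z_p$-modules. Each term of $\Theta^R\cK_\beta$ is a sum of shifts of $\delta$ and a negligible sheaf. On such terms, $\Hom^{i,*}(\cP^\bullet,-)$ vanishes for $i\ne0$. So $\Hom^{*,*}(\cP^\bullet,\Theta^R\cK_\beta)$ is the cohomology of the complex obtained by applying $\Hom^{0,*}(\cP^\bullet,-)$ term by term. By \eqref{eval}, this is the complex in the statement.
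\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Write $\kappa$ as the closure of $\beta\in Br_m$ with $m\geq2$. Propositions~\ref{GPS} and~\ref{global}, Corollary~\ref{same} and Lemma~\ref{cupL} give
\[
HF^*(L,\phi_\beta L)\otimes\Z_p\cong\Hom^*_\cD(L,\Phi_\beta L)\cong\Hom^*_\cG(\Theta\delta,T_\beta\Theta\delta).
\]
Combining this with Propositions~\ref{lagr} and~\ref{degen}, we obtain
\[
\krs^k(\kappa)\otimes\Z_p\cong\kr_{(n)}^{k+c_1'\wri(\beta)+c_2'}(\kappa')\otimes\Z_p .
\]
Here $c_1',c_2'$ do not depend on $\beta\in Br_m$. Moreover, for fixed $n$, either $\kappa'=\kappa$ for all links or $\kappa'=\kappa^!$ for all links.

Both theories assign to an unlink the corresponding tensor power of $H^{*+n-1}(\CP^{n-1})$; see \cite{M} for the symplectic one. Taking $\beta=1$ shows that $c'_2=0$, and then $\beta=s_1$ shows that $c_1'=0$. By the computation in \cite[Section 9]{M}, the symplectic invariant of the left-handed trefoil lies in positive degrees. In our conventions this forces $\kappa'=\kappa^!$.

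Thus the finitely generated abelian groups $\krs^k(\kappa)$ and $\kr^k_{(n)}(\kappa^!)$ become isomorphic over $\Z_p$ for every prime $p$. They are therefore isomorphic. \qed

\section{Other link invariants}

Our isomorphism is assembled one prime at a time, and we make no claim that it is natural under link cobordisms.

Manolescu \cite[Section 10.1]{M} also proposed Floer-theoretic invariants of links coloured by exterior powers. For those, the exceptional locus at a wall is stratified by Grassmannian bundles. The two-step filtration of Section~\ref{sec:compare} would have to be replaced by a longer one. We expect the method to extend to that setting, but we have not carried this out.

\begin{thebibliography}{ADLSZ}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem[AS1]{AS1} M. Abouzaid and I. Smith, \emph{The symplectic arc algebra is formal}, Duke Math. J. 165 (2016).

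\bibitem[AS2]{AS2} M. Abouzaid and I. Smith, \emph{Khovanov homology from Floer cohomology}, J. Amer. Math. Soc. 32 (2019).

\bibitem[AR]{AR} P. Achar and S. Riche, \emph{Modular perverse sheaves on flag varieties II: Koszul duality and formality}, Duke Math. J. 165 (2016); arXiv:1401.7256.

\bibitem[ADLSZ]{ADLSZ} M. Aganagic, I. Danilenko, Y. Li, V. Shende and P. Zhou, \emph{Quiver Hecke algebras from Floer homology in Coulomb branches}, arXiv:2406.04258.

\bibitem[AHM]{AHM} A. Alishahi, K. Hendricks and C. Y. Mak, \emph{Symmetries of symplectic Khovanov--Rozansky homology}, arXiv:2611.23437.

\bibitem[BC]{BC} S. Bai and L. C\^ot\'e, \emph{On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov}, arXiv:2110.10663.

\bibitem[Ca]{Ca} S. Cautis, \emph{Clasp technology to knot homology via the affine Grassmannian}, Math. Ann. 363 (2015).

\bibitem[CN]{CN} T.-H. Chen and D. Nadler, \emph{Real and symmetric matrices}, arXiv:2006.10279.

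\bibitem[CR]{CR} J. Chuang and R. Rouquier, \emph{Perverse equivalences}, preprint.

\bibitem[CGH]{CGH} L. C\^ot\'e, B. Gammage and J. Hilburn, \emph{Hypertoric Fukaya categories and categories $\mathcal O$}, arXiv:2406.01379.

\bibitem[CKNS]{CKNS} L. C\^ot\'e, C. Kuo, D. Nadler and V. Shende, \emph{Perverse microsheaves}, arXiv:2209.12998.

\bibitem[FSS]{FSS} K. Fukaya, P. Seidel and I. Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

\bibitem[GPS2]{GPS2} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024); arXiv:1809.03427.

\bibitem[GPS3]{GPS3} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024); arXiv:1809.08807.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

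\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A categorification of quantum $\mathfrak{sl}(n)$}, Quantum Topol. 1 (2010).

\bibitem[KR]{KR} M. Khovanov and L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).

\bibitem[KuL]{KuL} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem[LQR]{LQR} A. Lauda, H. Queffelec and D. Rose, \emph{Khovanov homology is a skew Howe $2$-representation of categorified quantum $\mathfrak{sl}(m)$}, arXiv:1212.6076.

\bibitem[LS]{LS} E. LePage and V. Shende, \emph{Aganagic's invariant is Khovanov homology}, preprint, 2025.

\bibitem[Lo]{Lo} I. Losev, \emph{Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities}, arXiv:1604.06678.

\bibitem[MW]{MW} M. Mackaay and B. Webster, \emph{Categorified skew Howe duality and comparison of knot homologies}, arXiv:1502.06011.

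\bibitem[Maf]{Maf} A. Maffei, \emph{Quiver varieties of type A}, Comment. Math. Helv. 80 (2005).

\bibitem[M]{M} C. Manolescu, \emph{Link homology theories from symplectic geometry}, Adv. Math. 211 (2007); arXiv:math/0601629.

\bibitem[MS]{MS} V. Mazorchuk and C. Stroppel, \emph{A combinatorial approach to functorial quantum $\mathfrak{sl}_k$ knot invariants}, Amer. J. Math. 131 (2009).

\bibitem[MV]{MV} I. Mirkovi\'c and M. Vybornov, \emph{On quiver varieties and affine Grassmannians of type A}, C. R. Math. Acad. Sci. Paris 336 (2003).

\bibitem[NS]{NS} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[N1]{N1} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).

\bibitem[N2]{N2} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. 91 (1998).

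\bibitem[N3]{N3} H. Nakajima, \emph{Reflection functors for quiver varieties and Weyl group actions}, Math. Ann. 327 (2003).

\bibitem[QR]{QR} H. Queffelec and D. Rose, \emph{The $\mathfrak{sl}_n$ foam $2$-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality}, Adv. Math. 302 (2016); arXiv:1405.5920.

\bibitem[SS]{SS} P. Seidel and I. Smith, \emph{A link invariant from the symplectic geometry of nilpotent slices}, Duke Math. J. 134 (2006).

\bibitem[Su]{Su} J. Sussan, \emph{Category $\mathcal O$ and $\mathfrak{sl}(k)$ link invariants}, Ph.D. thesis, Yale University, 2007.

\bibitem[Wa]{Wa} I. Waschkies, \emph{The stack of microlocal perverse sheaves}, Bull. Soc. Math. France 132 (2004).

\bibitem[We]{We} B. Webster, \emph{Comparison of canonical bases for Schur and universal enveloping algebras}, Transform. Groups 22 (2017).

\end{thebibliography}

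\end{document}
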